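\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\WFA}{WFA}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\val}{\nu}
\newcommand{\qs}{\mathcal Q}
\newcommand{\ext}{\mathrm{ExtCost}}

\title{The $k$-server problem with rejection has competitive ratio $2k+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-server problem with rejection, a request may be left unserved for a penalty. The deterministic competitive ratio was known to lie between $2k+1$ and $4k-1$. We prove that it is $2k+1$ on every metric space with more than $k$ points. The work function algorithm attains this ratio, even when a request charges an arbitrary convex nonincreasing function of the number of servers at each point.

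The proof builds on the determinant potential with which Coester, Koutsoupias and Zbysi\'nski proved the $k$-server conjecture. We represent a penalty by the rescaling of one column, and bound its effect by adding $k+1$ columns to the potential matrix, one at a time. A linear variant of the potential gives the optimal ratio $2m-1$ for online transportation from $m$ sites that may be restocked. This yields the optimal deterministic ratio $2n-3$ for the taxi problem on $n$ points, and the transportation conjecture of Kalyanasundaram and Pruhs for every $m$.
\end{abstract}

\section{Introduction}\label{sec:intro}
The $k$-server problem with rejection, introduced by Bittner, Imreh and Nagy-Gy\"orgy~\cite{BIN14}, is the prize-collecting version of the $k$-server problem~\cite{MMS90}. An online algorithm controls $k$ servers in a metric space. Each request names a point and a penalty, and the algorithm must either bring a server to the point or pay the penalty. Its cost is the distance traveled plus the penalties paid.

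The option to reject makes the problem harder. It was shown in~\cite{BIN14} that no deterministic algorithm has a ratio below $2k+1$ on any metric space with at least $k+1$ points. The same paper proved that the \emph{work function algorithm (WFA)} attains $2k+1$ on the line and for $k=2$, and that it is $(4k-1)$-competitive in general. For paging with rejection, Epstein, Imreh, Levin and Nagy-Gy\"orgy~\cite{EILN15} obtained the tight ratio $2k+1$, and they gave an upper bound of $2k+2$ for file caching, which includes weighted paging.

The ordinary $k$-server problem long had a similar gap, between $k$~\cite{MMS90} and $2k-1$~\cite{KP95}. Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} recently closed it by writing work function values as valuations of determinants. Their treatment of a request overwrites a row of a matrix, which reflects that every solution has to visit the requested point. We develop their method so that solutions which skip the point are retained, and show that WFA is $(2k+1)$-competitive with rejection on all metric spaces.

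\subsection{Preliminaries and our results}
We work in a more general model. The servers start at points $s_1,\dots,s_k$ of a metric space $(\mathcal M,d)$. The request at time $t\in\{1,\dots,T\}$ is a finite set $R_t$ of \emph{demands}. Each demand $r$ has a location and a finite penalty $\pi_r\ge0$. After the algorithm has moved, each server may cover one demand at its location, and the penalties of the uncovered demands of $R_t$ are paid.

The rejection problem is the case $|R_t|=1$. The model also captures a cost $f(j)\ge0$ for having $j$ servers at a point, if $f$ is convex and nonincreasing. Indeed, place $k$ demands there with penalties $f(i-1)-f(i)$ for $i=1,\dots,k$. Then $j$ servers leave $f(j)-f(k)$ to be paid, and the remaining cost $f(k)$ is the same for all algorithms.

Let $M$ contain one label for each initial server and one for each demand. Different labels may have distance zero. A \emph{configuration} is a set of $k$ labels, and $C_0=\{s_1,\dots,s_k\}$. We write $D(X,Y)$ for the cost of a cheapest perfect matching between configurations $X$ and $Y$, and $\cl(X)$ for the sum of the $\binom k2$ distances within $X$. The penalty of $X$ at time $t$ is
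\[
c_t(X)=\sum_{r\in R_t\setminus X}\pi_r.
\]
The \emph{closure} of a function $f$ from configurations to $\R\cup\{\infty\}$ is
\[
\overline f(X)=\min_Y\{f(Y)+D(Y,X)\}.
\]
It satisfies $\overline f(X)\le\overline f(Y)+D(Y,X)$, so taking the closure a second time changes nothing. The \emph{work functions} are given by
\begin{equation}\label{eq:recurrence}
w_0(X)=D(C_0,X),\qquad w_t=\overline{w_{t-1}+c_t}.
\end{equation}
The value $w_t(X)$ is the least cost of handling the first $t$ requests and ending at the locations of $X$, and the offline optimum is $\OPT=\min_Xw_T(X)$. At time $t$, WFA moves to a configuration $C_t$ that minimizes
\begin{equation}\label{eq:wfa}
w_{t-1}(C_t)+c_t(C_t)+D(C_t,C_{t-1}).
\end{equation}
There is always a minimizer inside $C_{t-1}\cup R_t$, and the algorithm picks such a one, so it is online. We denote its total cost by $\WFA$.

Appendix~\ref{app} verifies these routine facts and the next lemma. The lemma is the extended-cost method~\cite{CL92} in its usual form for task systems~\cite{BE98}.

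\begin{lemma}[Accounting with penalties]\label{lem:accounting}
Let $\ext_t=\max_X(w_t(X)-w_{t-1}(X))$. Then
\[
\WFA+\OPT\le2\sum_{t=1}^T\ext_t.
\]
\end{lemma}

Our main result matches the lower bound of~\cite{BIN14} on every metric space with more than $k$ points.

\begin{theorem}\label{thm:main}
On every metric space, for every initial configuration $C_0$ and every finite sequence of requests with penalties,
\[
\WFA\le(2k+1)\OPT+2\cl(C_0).
\]
\end{theorem}

Our second result concerns servers that are used up. In \emph{online transportation with restocking}, units are stored at a set $P\subseteq\mathcal M$ of $m$ sites. Some units are present from the start, and others are delivered to sites between requests. A request is a point $r_t\in\mathcal M$. It must be assigned at once and for good to an unused unit that is already present, at a cost equal to their distance. We assume that such a unit always exists, which does not depend on the algorithm. Section~\ref{sec:transport} defines WFA for this problem and proves the following bound.

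\begin{theorem}\label{thm:transport}
For online transportation with restocking from $m$ sites in any metric space,
\[
\WFA\le(2m-3)\OPT+2\sum_{t=1}^Td(r_t,P)\le(2m-1)\OPT.
\]
\end{theorem}

Without deliveries, this is the ratio conjectured by Kalyanasundaram and Pruhs~\cite{KP98}. It is optimal already when each site holds one unit~\cite{KP93,KMV94}.

With deliveries, the model includes the (hard) $k$-taxi problem~\cite{CK19} on a finite metric space. There a request is a pair $(r,s)$. A taxi must travel to $r$, paying the distance, and is then carried to $s$ for free.

\begin{corollary}\label{cor:taxi}
For every $k$, the $k$-taxi problem on any metric space with $n\ge2$ points has a deterministic $(2n-3)$-competitive algorithm. For every $k\ge n-1$, there is an $n$-point metric space on which no deterministic algorithm has a smaller ratio.
\end{corollary}

\subsection{Overview of the proofs}
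As in~\cite{CKZ26}, we attach to each label $x$ a column $q_x\in\K^k$, where $\K$ is a field of formal expressions in a symbol $z$. Costs appear as exponents of $z$, and the valuation $\val$ reads off the lowest exponent. The potential is the least valuation of a maximal minor of the matrix with columns $z^{-d(x,y)}q_xq_y$, where $q_xq_y$ is a product of linear polynomials. After a shift by the penalties seen so far, we obtain numbers $\Psi_t$ with
\begin{equation}\label{eq:three}
\Psi_0\ge-\cl(C_0),\qquad
\Psi_t-\Psi_{t-1}\ge\ext_t,\qquad
\Psi_T\le(k+1)\OPT.
\end{equation}
Together with Lemma~\ref{lem:accounting}, these imply Theorem~\ref{thm:main}.

The representation, the potential and the last inequality of~\eqref{eq:three} come from~\cite{CKZ26}. The update rule and the proof of the middle inequality are new. We regard a penalty $\pi$ for missing $r$ as a charge of $\pi$ to everyone, followed by a discount of $\pi$ for the configurations that contain $r$. A request then splits into operations of two kinds:
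\begin{enumerate}
\item \emph{Discounting} multiplies the single column $q_r$ by $z^{-\pi}$.
\item \emph{Spreading} replaces each column by a generic combination of all columns, weighted by distance. This performs the closure in~\eqref{eq:recurrence}.
\end{enumerate}
By the triangle inequality, spreading cannot lower the potential. The uniform charge raises it by $(k+1)\pi$. A discount changes many columns of the potential matrix, but we show that adding just $k+1$ columns accounts for all the changes. Each of the first $k$ lowers the potential by at most $\pi$. The last one, a multiple of $q_r^2$, lowers it by at most $\pi-\alpha$, where $\alpha$ is the extended cost caused by the demand. The net gain is therefore at least $\alpha$.

For transportation, the quadratic potential would give a ratio that grows with the number of units. We instead fix one of the two points in each pair to be a site. This leaves one minimum of minors for each site, whatever its stock.

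\subsection{Related work}
\paragraph{Penalties and allocation.}
With $k$ servers on $k+1$ points, rejection is a metrical task system whose state is the uncovered point, and $2k+1$ is the ratio of Borodin, Linial and Saks~\cite{BLS92} for $k+1$ states. Theorem~\ref{thm:main} says that further points do not make the problem harder. Costs that depend on the number of servers at a point define the allocation problem of Cot\'e, Meyerson and Poplawski~\cite{CMP08}. Bansal and Coester~\cite{BC22} studied a version with a divisible resource. Our theorem covers indivisible servers with convex costs. It does not cover nonconvex costs, or the excursions of~\cite{MMS90}, where the price of remote service depends on the position of the server.

\paragraph{Online transportation.}
Harada and Itoh~\cite{HI25} gave the first deterministic ratio linear in $m$, namely $8m-5$. It was improved to $8m-7$ by Arndt, Moseley, Pruhs and Uetz~\cite{AMPU26}, to about $6.66m$ by Seth, Das and Raghvendra~\cite{SDR26}, and to about $5.64m$ by Jeang~\cite{Jea26}. The algorithm we analyze is the work function algorithm for matching, which Koutsoupias and Nanavati~\cite{KN03} studied on the line.

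\paragraph{The $k$-taxi problem.}
Coester, Huang and Poon~\cite{CHP26} proved a deterministic ratio of $81^{k-1}$ on all metrics. On $n$ points with aspect ratio $\Delta$, there are randomized algorithms with ratios $O(n^2\log^2k\log n)$~\cite{BBCS21} and $O(\log^3\Delta\log^2(nk\Delta))$~\cite{GKP24}. The bound in Corollary~\ref{cor:taxi} is deterministic and depends on $n$ alone. Our lower bound adapts the star construction for online matching~\cite{KP93,KMV94}; the related ratio $2k-1$ for taxis on weighted stars is noted in~\cite{CK19}.

\paragraph{Valuated matroids.}
Valuations of maximal minors are the basic examples of the valuated matroids of Dress and Wenzel~\cite{DW92}. Their exchange property is the quasiconvexity of~\cite{KP95}. Lemmas~\ref{lem:cramer} and~\ref{lem:site} below are determinant counterparts of the duality lemma of~\cite{KP95}, and they follow the use of Cramer's rule in~\cite[Lemma~4.3]{CKZ26}.

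\section{From penalties to column operations}\label{sec:columns}
In this section we construct matrices whose minors encode the work functions~\eqref{eq:recurrence}.

\subsection{Valuations and generic coefficients}
Let $\F$ be the field of rational functions over $\mathbb Q$ in independent variables, one for each coefficient $\xi$ or $\gamma$ introduced below. A \emph{formal sum} is a finite expression $f=\sum_af_az^a$ with real exponents and coefficients $f_a\in\F$. Its valuation $\val(f)$ is the least $a$ with $f_a\ne0$, and $\val(0)=\infty$. Lowest terms multiply, so formal sums form an integral domain. Let $\K$ be its field of fractions, with $\val(f/g)=\val(f)-\val(g)$. For all $f,g\in\K$,
\begin{equation}\label{eq:val}
\val(fg)=\val(f)+\val(g),\qquad\val(f+g)\ge\min\{\val(f),\val(g)\}.
\end{equation}

\begin{lemma}[Distinct monomials do not cancel]\label{lem:generic}
Let $\eta_1,\dots,\eta_\ell$ be distinct monomials in a set of coefficient variables, and let $f_1,\dots,f_\ell$ be formal sums in which these variables do not occur. Then $\val(\sum_i\eta_if_i)=\min_i\val(f_i)$.
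\end{lemma}
\begin{proof}
The coefficient of $z^a$ in the sum is $\sum_i\eta_i(f_i)_a$. The $\eta_i$ are linearly independent over the field generated by the other variables. So this coefficient vanishes only if every $(f_i)_a$ does.
\end{proof}

\subsection{Discounting and spreading}
A \emph{state} is a family $q=(q_x)_{x\in M}$ of columns that span $\K^k$ and whose entries are formal sums. Its \emph{value function} is
\[
v_q(\{x_1,\dots,x_k\})=\val\bigl(\det(q_{x_1},\dots,q_{x_k})\bigr).
\]

To \emph{discount} a label $r$ by $\pi\ge0$, set $q'_r=z^{-\pi}q_r$ and keep the other columns. The result is a state with
\begin{equation}\label{eq:discount}
v_{q'}(X)+\pi=
\begin{cases}
v_q(X),&r\in X,\\
v_q(X)+\pi,&r\notin X.
\end{cases}
\end{equation}

To \emph{spread} a state, take variables $\xi_{y,x}$, for $x,y\in M$, that have not been used before, and set
\begin{equation}\label{eq:spread}
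q'_x=\sum_{y\in M}\xi_{y,x}z^{d(y,x)}q_y.
\end{equation}

\begin{lemma}[Spreading computes the closure]\label{lem:closure}
The columns~\eqref{eq:spread} form a state with $v_{q'}=\overline{v_q}$.
\end{lemma}
\begin{proof}
By multilinearity,
\[
\det(q'_{x_1},\dots,q'_{x_k})
=\sum_{(y_1,\dots,y_k)}\Bigl(\prod_{i=1}^k\xi_{y_i,x_i}\Bigr)
z^{\sum_id(y_i,x_i)}\det(q_{y_1},\dots,q_{y_k}).
\]
Only tuples of distinct labels contribute. Such a tuple specifies a configuration $Y$ and a matching of $Y$ to $X=\{x_1,\dots,x_k\}$. Different tuples carry different monomials, so by Lemma~\ref{lem:generic} the valuation is $\min_Y\{v_q(Y)+D(Y,X)\}$. This is finite, and hence the new columns span.
\end{proof}

Let $q^{\mathrm{init}}$ have the unit vector $e_i$ at label $s_i$, for $i=1,\dots,k$, and zero columns elsewhere. Spread it to obtain $q^0$. For $t\ge1$, obtain $q^t$ from $q^{t-1}$ by discounting each $r\in R_t$ by $\pi_r$, in any order, and then spreading once. Let $\Pi_t$ be the sum of the penalties of all demands in $R_1,\dots,R_t$.

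\begin{theorem}[The state encodes the work function]\label{thm:state}
For every $t\ge0$ we have $w_t=v_{q^t}+\Pi_t$.
\end{theorem}
\begin{proof}
The value function of $q^{\mathrm{init}}$ is zero at $C_0$ and infinite elsewhere, so its closure is $w_0$. Suppose the claim holds at time $t-1$. By~\eqref{eq:discount}, the value function after the discounts of time $t$ is $w_{t-1}+c_t-\Pi_t$. By Lemma~\ref{lem:closure} and~\eqref{eq:recurrence}, spreading turns it into $w_t-\Pi_t$.
\end{proof}

\section{Maximal minors and quadratic products}\label{sec:minors}
We now collect the linear algebra needed to define the potential and to compare its values.

\subsection{Integral combinations of columns}
For a matrix $G$ over $\K$ of full row rank, let $\mu(G)$ be the least valuation of a maximal minor. A linear combination is \emph{integral} if all its coefficients have nonnegative valuation. By~\eqref{eq:val}, an integral combination of integral combinations is again integral.

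\begin{lemma}[Comparing minors]\label{lem:rules}
Let $G$ and $G'$ have full row rank and the same number of rows.
\begin{enumerate}
\item[(a)] If each column of $G'$ is an integral combination of columns of $G$, then $\mu(G')\ge\mu(G)$.
\item[(b)] Each column of $G$ is an integral combination of the columns of any minor that attains $\mu(G)$.
\item[(c)] If $a\ge0$ and $z^ag$ is an integral combination of columns of $G$, then $\mu([\,G\ g\,])\ge\mu(G)-a$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), multilinearity writes each maximal minor of $G'$ as an integral combination of maximal minors of $G$. Now apply~\eqref{eq:val}.

For (b), Cramer's rule expresses each nonzero coefficient, up to sign, as a maximal minor of $G$ divided by the chosen minor. The denominator has the least possible valuation.

For (c), a minor that avoids $g$ has valuation at least $\mu(G)$. A minor that uses $g$ is $z^{-a}$ times a maximal minor of $[\,G\ z^ag\,]$, so by (a) its valuation is at least $\mu(G)-a$.
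\end{proof}

\subsection{The symmetric square}
Regard $a\in\K^k$ as the polynomial $\sum_ia_ie_i$ in commuting symbols $e_1,\dots,e_k$. The product $ab$ of two vectors then lies in the space $\Sym^2\K^k$ of homogeneous quadratic polynomials. We write its elements as columns in the basis $(e_ie_j)_{i\le j}$. The following identity is classical; see~\cite[Lemma~3.1]{CKZ26}.

\begin{lemma}\label{lem:sym}
If $A$ is an invertible $k\times k$ matrix with columns $a_1,\dots,a_k$, then the matrix with columns $(a_ia_j)_{i\le j}$ has determinant $(\det A)^{k+1}$.
\end{lemma}
\begin{proof}
This matrix represents the map that $A$ induces on quadratic polynomials. Over an algebraic closure of $\K$, choose a basis in which $A$ is triangular, with diagonal $\lambda_1,\dots,\lambda_k$. In the lexicographically ordered products of this basis, the induced map is triangular with diagonal $(\lambda_i\lambda_j)_{i\le j}$. Each $\lambda_i$ occurs $k+1$ times in the product of these entries.
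\end{proof}

\section{The potential and its change under the two operations}\label{sec:step}
For a state $q$, define
\[
\qs(q)=[\,z^{-d(x,y)}q_xq_y\,]_{\{x,y\}},\qquad\Psi(q)=\mu(\qs(q)).
\]
There is one column for each unordered pair of labels, including the pairs with $x=y$. The matrix has full row rank by Lemma~\ref{lem:sym}. The potential at time $t$ is
\[
\Psi_t=\Psi(q^t)+(k+1)\Pi_t.
\]

\subsection{Spreading does not lower the potential}
\begin{lemma}\label{lem:spread}
If $q'$ is obtained by spreading $q$, then $\Psi(q')\ge\Psi(q)$.
\end{lemma}
\begin{proof}
For labels $x,x'$, equation~\eqref{eq:spread} gives
\[
z^{-d(x,x')}q'_xq'_{x'}
=\sum_{y,y'\in M}\xi_{y,x}\xi_{y',x'}\,
z^{d(x,y)+d(y,y')+d(y',x')-d(x,x')}\cdot z^{-d(y,y')}q_yq_{y'}.
\]
By the triangle inequality, this is an integral combination of columns of $\qs(q)$. Apply Lemma~\ref{lem:rules}(a).
\end{proof}

\subsection{The extended cost of one demand}
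Let $q'$ be obtained from a state $q$ by discounting $r$ by $\pi$, and write $v=v_q$ and $v'=v_{q'}$. We do not assume $v=\overline v$, since other demands of the same request may already have been discounted. Define the \emph{extended cost of the discount} by
\begin{equation}\label{eq:alpha}
\alpha=\max_X\bigl(\overline{v'}(X)+\pi-\overline v(X)\bigr).
\end{equation}
By~\eqref{eq:discount} we have $v\le v'+\pi\le v+\pi$. These inequalities pass to the closures, so $0\le\alpha\le\pi$. Put
\[
h_x=z^{-d(r,x)}q_x,\qquad H=[h_x]_{x\in M}.
\]

\begin{lemma}\label{lem:cramer}
The vector $z^{-\alpha}q_r$ is an integral combination of columns of $H$.
\end{lemma}
\begin{proof}
Let $X$ attain the maximum in~\eqref{eq:alpha}, and choose $Y$ with $\overline v(X)=v(Y)+D(Y,X)$. Since $\overline{v'}(X)\le\overline{v'}(Y)+D(Y,X)$, we have
\begin{equation}\label{eq:atY}
\alpha\le\overline{v'}(Y)+\pi-v(Y).
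\end{equation}
The value $v(Y)$ is finite, so the columns of $Y$ form a basis. Write $q_r=\sum_{y\in Y}\beta_yq_y$.

Consider $y\in Y$ with $\beta_y\ne0$. Then either $r\notin Y$ or $y=r$. In both cases $Y-y+r$ is a configuration that contains $r$, and Cramer's rule gives
\[
\val(\beta_y)=v(Y-y+r)-v(Y).
\]
By the definition of the closure and~\eqref{eq:discount},
\[
\overline{v'}(Y)+\pi\le v'(Y-y+r)+\pi+d(r,y)=v(Y-y+r)+d(r,y).
\]
With~\eqref{eq:atY}, this shows $\alpha\le\val(\beta_y)+d(r,y)$. Therefore the combination
\[
z^{-\alpha}q_r=\sum_{y\in Y}\beta_yz^{d(r,y)-\alpha}h_y
\]
is integral.
\end{proof}

\subsection{Why $k+1$ new columns account for a discount}
\begin{lemma}\label{lem:discount}
The discount satisfies $\Psi(q')+(k+1)\pi\ge\Psi(q)+\alpha$.
\end{lemma}
\begin{proof}
Choose columns $b_1,\dots,b_k$ of $H$ whose determinant has valuation $\mu(H)$. By Lemma~\ref{lem:rules}(b), each $h_x$ is an integral combination of them. By Lemma~\ref{lem:cramer}, so is $z^{-\alpha}q_r$. Define
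\[
g_i=z^{-\pi}q_rb_i\quad(1\le i\le k),\qquad g_{k+1}=z^{-2\pi}q_r^2.
\]
We append these columns to $\qs(q)$ in order, and apply Lemma~\ref{lem:rules}(c) each time.

For every label $x$, the product $q_rh_x$ is the column of $\qs(q)$ for the pair $\{r,x\}$. So for $i\le k$, the vector $z^\pi g_i=q_rb_i$ is already a column, and appending $g_i$ lowers $\mu$ by at most $\pi$. Next,
\[
z^{\pi-\alpha}g_{k+1}=z^{-\pi}q_r\cdot(z^{-\alpha}q_r)
\]
is an integral combination of $g_1,\dots,g_k$. Since $\pi-\alpha\ge0$, appending $g_{k+1}$ lowers $\mu$ by at most $\pi-\alpha$. The enlarged matrix $G$ thus satisfies
\[
\mu(G)\ge\Psi(q)-k\pi-(\pi-\alpha).
\]

It remains to compare $\qs(q')$ with $G$. A column of $\qs(q')$ whose pair avoids $r$ is a column of $\qs(q)$. The column for $\{r,x\}$ with $x\ne r$ is $z^{-\pi}q_rh_x$, which is an integral combination of $g_1,\dots,g_k$. The column for $\{r,r\}$ is $g_{k+1}$. Hence $\Psi(q')\ge\mu(G)$ by Lemma~\ref{lem:rules}(a).
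\end{proof}

\begin{corollary}[Increase at a request]\label{cor:step}
For every $t\ge1$ we have $\Psi_t-\Psi_{t-1}\ge\ext_t$.
\end{corollary}
\begin{proof}
Let $\pi_1,\dots,\pi_\ell$ be the penalties of $R_t$ in the order of discounting, and let $\alpha_1,\dots,\alpha_\ell$ be the extended costs of these discounts. Let $v_j$ be the value function after $j$ of them. By Theorem~\ref{thm:state} and Lemma~\ref{lem:closure}, $w_{t-1}=\overline{v_0}+\Pi_{t-1}$ and $w_t=\overline{v_\ell}+\Pi_t$. So for every configuration $X$,
\[
w_t(X)-w_{t-1}(X)=\sum_{j=1}^\ell\bigl(\overline{v_j}(X)+\pi_j-\overline{v_{j-1}}(X)\bigr)\le\sum_{j=1}^\ell\alpha_j.
\]
Apply Lemma~\ref{lem:discount} to each discount and Lemma~\ref{lem:spread} to the spreading that follows. This gives $\sum_j\alpha_j\le\Psi_t-\Psi_{t-1}$.
\end{proof}

\section{The potential at the start and at the end}\label{sec:ends}
Only the two outer inequalities of~\eqref{eq:three} are left. The second is the argument of~\cite[Lemma~5.1]{CKZ26}.

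\begin{lemma}[Endpoint bounds]\label{lem:ends}
We have $\Psi_0\ge-\cl(C_0)$, and $\Psi_T\le(k+1)w_T(X)-\cl(X)$ for every configuration $X$.
\end{lemma}
\begin{proof}
The nonzero columns of $\qs(q^{\mathrm{init}})$ are $z^{-d(s_i,s_j)}e_ie_j$ for $i\le j$. They form a diagonal matrix, so $\Psi(q^{\mathrm{init}})=-\cl(C_0)$. Lemma~\ref{lem:spread} gives the first claim.

For the second, take the minor of $\qs(q^T)$ indexed by the pairs within $X$. By Lemma~\ref{lem:sym}, its valuation is $(k+1)v_{q^T}(X)-\cl(X)$, which is therefore an upper bound on $\Psi(q^T)$. Add $(k+1)\Pi_T$ and use Theorem~\ref{thm:state}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:step} and Lemma~\ref{lem:ends}, with $X$ a minimizer of $w_T$,
\[
\sum_{t=1}^T\ext_t\le\Psi_T-\Psi_0\le(k+1)\OPT+\cl(C_0).
\]
Lemma~\ref{lem:accounting} now gives $\WFA\le2(k+1)\OPT+2\cl(C_0)-\OPT$.
\end{proof}

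\section{Transportation and taxis: one matrix for each site}\label{sec:transport}
We turn to Theorem~\ref{thm:transport}. Here it is convenient to index the work function by the units that have been used, so that each request adds a row to the matrix.

\subsection{The algorithm and the potential}
Let $U$ be the set of all units of the instance. In distances, a unit stands for its site. For a set $X$ of $t$ units, let $W_t(X)$ be the least cost of a bijection from $r_1,\dots,r_t$ to $X$ in which each request receives a unit delivered before it. Put $W_t(X)=\infty$ if there is no such bijection. Then $\OPT=\min_XW_T(X)$.

WFA starts with $X_0=\emptyset$. It assigns $r_t$ to a delivered unit $u_t\notin X_{t-1}$ that minimizes
\[
W_t(X_{t-1}+u_t)+d(r_t,u_t),
\]
and sets $X_t=X_{t-1}+u_t$. Its own assignment shows that $W_t(X_t)$ is finite. The amortized costs
\[
E_t=d(r_t,u_t)+W_t(X_t)-W_{t-1}(X_{t-1})
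\]
satisfy
\begin{equation}\label{eq:amortized}
\sum_{t=1}^TE_t=\WFA+W_T(X_T)\ge\WFA+\OPT.
\end{equation}

For each site $p$, define a matrix $A^p$ with rows $1,\dots,T$ and columns $U$ by
\[
(A^p)_{t,u}=
\begin{cases}
\gamma_{t,u}\,z^{d(r_t,u)+d(u,p)-d(r_t,p)},&\text{if $u$ is delivered before request $t$},\\
0,&\text{otherwise},
\end{cases}
\]
where the $\gamma_{t,u}$ are independent variables. The exponent is the detour incurred by traveling from $r_t$ to $p$ through $u$. Let $A^p_t$ consist of the first $t$ rows, and let $A^p_t[X]$ be its submatrix on a set $X$ of $t$ columns. Different bijections contribute different monomials to the determinant, so Lemma~\ref{lem:generic} gives
\begin{equation}\label{eq:siteminor}
\val(\det A^p_t[X])=W_t(X)+\sum_{u\in X}d(u,p)-\sum_{i=1}^td(r_i,p).
\end{equation}
In particular, $A^p_t$ has full row rank. Put $\Phi_t(p)=\mu(A^p_t)$, where the empty determinant is $1$ and so $\Phi_0(p)=0$. The potential is $\sum_{p\in P}\Phi_t(p)$.

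\subsection{The nearest site pays for a request}
\begin{lemma}\label{lem:site}
For every site $p$ and every $t\ge1$,
\[
\Phi_t(p)-\Phi_{t-1}(p)\ge\max\{0,\;E_t-2d(r_t,p)\}.
\]
\end{lemma}
\begin{proof}
Suppose that, after we subtract some combination of the earlier rows from the last row of $A^p_t$, all entries of that row have valuation at least $a$. The subtraction preserves every maximal minor. Expanding these minors along the last row and using~\eqref{eq:val} gives $\Phi_t(p)\ge\Phi_{t-1}(p)+a$. With no subtraction, the triangle inequality allows $a=0$.

For the other bound, write $X=X_{t-1}$. The matrix $A^p_{t-1}[X]$ is invertible by~\eqref{eq:siteminor}, so we can make the last row vanish on $X$. For $u\notin X$, the resulting entry $\beta_u$ satisfies
\[
\det A^p_t[X+u]=\pm\beta_u\det A^p_{t-1}[X].
\]
If $u$ has not been delivered yet, its column is zero and $\beta_u=0$. Otherwise, by~\eqref{eq:siteminor}, the triangle inequality and the choice of $u_t$,
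\begin{align*}
\val(\beta_u)&=W_t(X+u)-W_{t-1}(X)+d(u,p)-d(r_t,p)\\
&\ge W_t(X+u)-W_{t-1}(X)+d(r_t,u)-2d(r_t,p)\\
&\ge E_t-2d(r_t,p).
\end{align*}
So we may take $a=E_t-2d(r_t,p)$.
\end{proof}

\begin{lemma}[Final value]\label{lem:sitefinal}
We have $\sum_{p\in P}\Phi_T(p)\le2(m-1)\OPT$.
\end{lemma}
\begin{proof}
Let an optimal solution assign $r_t$ to the unit $o_t$. Equation~\eqref{eq:siteminor} with $X=\{o_1,\dots,o_T\}$ gives
\[
\Phi_T(p)\le\sum_{t=1}^T\bigl(d(r_t,o_t)+d(o_t,p)-d(r_t,p)\bigr).
\]
The $t$th term is zero when $p$ is the site of $o_t$. For each of the other $m-1$ sites, it is at most $2d(r_t,o_t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
In Lemma~\ref{lem:site}, use the second bound for a site nearest to $r_t$, and the bound $0$ for all other sites. This gives
\[
E_t\le\sum_{p\in P}\bigl(\Phi_t(p)-\Phi_{t-1}(p)\bigr)+2d(r_t,P).
\]
Sum over $t$, and apply~\eqref{eq:amortized} and Lemma~\ref{lem:sitefinal}, to obtain
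\[
\WFA+\OPT\le2(m-1)\OPT+2\sum_{t=1}^Td(r_t,P).
\]
Finally, $\sum_td(r_t,P)\le\OPT$ because every unit lies at a site.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:taxi}]
Make all $n$ points sites, and make each initial taxi a unit. Treat a taxi request $(r,s)$ as a request at $r$ followed by the delivery of a unit to $s$. An assignment of requests to units is then the same as a schedule in which an empty taxi moves only to make a pickup. By the triangle inequality, some optimal schedule has this form. Since $d(r_t,P)=0$ for all $t$, Theorem~\ref{thm:transport} gives the ratio $2n-3$. The lower bound is proved in Appendix~\ref{app}.
\end{proof}

\appendix
\section{Omitted proofs}\label{app}

\subsection*{The work function and the online implementation}
Unrolling~\eqref{eq:recurrence} shows that $w_t(X)$ is the minimum of
\[
\sum_{i=1}^t\bigl(D(Y_{i-1},Y_i)+c_i(Y_i)\bigr)+D(Y_t,X)
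\]
over sequences of configurations with $Y_0=C_0$. Each such sequence describes a schedule of at most this cost that ends at the locations of $X$. Conversely, take any schedule, and postpone the moves of each server until it covers a demand or the schedule ends. This does not increase the cost. Give each server the label of the last demand it covered, or its initial label if there is none. These labels are distinct, so we obtain a sequence as above. Hence $w_t(X)$ has the stated meaning and does not depend on later requests, and $\OPT=\min_Xw_T(X)$.

Now let $Y$ minimize~\eqref{eq:wfa}, and suppose that some $y\in Y$ lies outside $C_{t-1}\cup R_t$. By the triangle inequality, some cheapest matching between $Y$ and $C_{t-1}$ matches each common label to itself. It matches $y$ to a label $x\in C_{t-1}\setminus Y$. Replacing $y$ by $x$ lowers the distance to $C_{t-1}$ by at least $d(x,y)$, raises $w_{t-1}$ by at most $d(x,y)$, and does not raise $c_t$. Repeating this step gives a minimizer inside $C_{t-1}\cup R_t$.

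\subsection*{Proof of Lemma~\ref{lem:accounting}}
\begin{proof}
Write $D_t=D(C_{t-1},C_t)$. By the choice of $C_t$,
\[
w_{t-1}(C_t)+c_t(C_t)+D_t=w_t(C_{t-1})\le w_t(C_t)+D_t\le w_{t-1}(C_t)+c_t(C_t)+D_t.
\]
So equality holds throughout, and therefore
\begin{align*}
c_t(C_t)&=w_t(C_t)-w_{t-1}(C_t)\le\ext_t,\\
D_t&=w_t(C_{t-1})-w_t(C_t)\le\ext_t+w_{t-1}(C_{t-1})-w_t(C_t).
\end{align*}
Add these bounds over all $t$, and use $w_0(C_0)=0$ and $w_T(C_T)\ge\OPT$.
\end{proof}

\subsection*{The lower bound in Corollary~\ref{cor:taxi}}
\begin{proof}
For $n=2$ the claimed bound is the trivial ratio $1$, so let $n\ge3$. Take a star with center $o$ and $n-1$ leaves, each at distance $1$ from $o$.

We may assume that the algorithm is lazy: it moves only the serving taxi, and it uses a taxi at the pickup point if there is one. Indeed, any algorithm can be simulated by a lazy one that maintains a cheapest matching between its own taxis and the simulated ones, with taxis at the same point matched to each other. It serves each request with the partner of the simulated serving taxi. Its movement is paid for by the decrease in the cost of the matching, which the shared ride does not increase.

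If both the algorithm and the adversary have a taxi at $x$, a request $(x,y)$ moves one taxi of each to $y$ at no cost. Call this a \emph{free move}. Let $B$ be the multiset with one taxi on each leaf. Since $k\ge n-1$, free moves bring both players to $B+S$, where $S$ is a multiset of spare taxis on leaves.

A phase starts from such a position with the request $(o,o)$. The algorithm pays $1$. Add the taxi at $o$ to the spare taxis. The position of the algorithm now has the form $B-j+S$ for a leaf $j$, which we call its \emph{gap}. Repeat the following step until every leaf has been the gap in this phase. Use free moves to put all spare taxis on a leaf other than the gap $j$, and then request $(j,j)$. The algorithm has no taxi at $j$ or at $o$. It therefore pays $2$, and its position again has the form $B-j'+S$, with a new gap $j'$.

If the phase ends, let $i$ be the final gap. Otherwise, let $i$ be a leaf that is never the gap. In both cases $(i,i)$ is not requested. The adversary serves $(o,o)$ from $i$ and keeps the position $B-i+S$, so it pays $1$ in the whole phase. If the phase never ends, the cost of the algorithm is unbounded. If it ends, the algorithm has paid at least $1+2(n-2)=2n-3$, and the two positions coincide. Placing one spare taxi on $i$ by a free move then prepares the next phase. The phases can be repeated indefinitely, so no additive constant permits a ratio below $2n-3$.
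\end{proof}

\end{document}
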